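\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\AGL}{AGL}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\title{Counting Solvable Polynomials of Prime Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11R32, 11R09; Secondary 11R45, 11G35}

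\begin{document}
\begin{abstract}
We determine how often an irreducible equation of large prime degree is solvable by radicals.
For every sufficiently large prime $p$, the number of irreducible monic integer polynomials of degree $p$ and height at most $H$ with solvable Galois group is asymptotic to $c_pH^{1+3/(p-1)}$, with an explicit constant $c_p>0$.
The main term comes from the translates of de Moivre's equation.
The number of all other solvable polynomials has exact order $H(\log H)^{p-1}$.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:introduction}
Enumerative Galois theory asks how many integer polynomials of given degree and bounded height have a prescribed Galois group.
Its most classical case is the frequency of equations that can be solved by radicals.

The height $H(f)$ of an integer polynomial is the largest absolute value of a coefficient.
Let $B_n(H)$ be the set of monic $f\in\ZZ[x]$ of degree $n$ with $H(f)\le H$.
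For a transitive group $G\le S_n$, let $B(H;G)\subset B_n(H)$ consist of the irreducible polynomials whose Galois group is conjugate to $G$.

Van der Waerden \cite{vdW} showed that almost all of $B_n(H)$ lies in $B(H;S_n)$, and Bhargava \cite{Bha} proved that for $n\ge3$ there are $O(H^{n-1})$ exceptions.
For an individual group $G\neq S_n$, the order of $|B(H;G)|$ is known in very few cases; see the discussion in \cite{LOT}.
An asymptotic formula for non-monic $D_4$ quartics was obtained only recently \cite{D4}.

We settle this problem for solvable polynomials of large prime degree.

\subsection*{Solvable polynomials}
For a prime $p$, set
\[
    \cS_p(H):=\{f\in B_p(H): f \text{ is irreducible and solvable by radicals}\}.
\]
By a theorem of Galois, these are the irreducible polynomials whose group is conjugate to a subgroup of $\AGL_1(\FF_p)$.

Chow and Dietmann \cite{CD} proved that $|\cS_5(H)|\ll H^{3.91}$.
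For large $p$, Lemke Oliver \cite[Corollary~1.3]{LO}, refining \cite[Corollary~3]{Bha}, obtained the exponent $p-cp/\log p$.
Lemke Oliver and Thorne \cite{LOT} bounded the cyclic contribution by $O(H^{3-2/p}(\log H)^{p-1})$.
The strongest previous result is due to Ben-Porath \cite{BP2} and rests on the uniform Bombieri--Lang theorem.
He proves that $|B(H;G)|\ll H^7$ for primitive $G\neq A_n,S_n$, and the weighted bound stated in \cite[\S1]{BP2}, with all weights equal to $2/(p-1)$, gives
\begin{equation}
\label{eq:previous}
    |\cS_p(H)|\ll H^{3+\epsilon}.
\end{equation}

Let $c_p$ be twice the area of the region
\[
    \Bigl\{(b,c)\in\RR^2:\ p\prod_{j=1}^{(p-1)/2}\bigl|c^2-4b\cos^2(\pi j/p)\bigr|\le 1\Bigr\}.
\]
This area is finite for $p\ge5$.

\begin{thm}
\label{thm:asymptotic}
    There is an absolute constant $p_0$ such that for every prime $p\ge p_0$, as $H\to\infty$,
    \[
        |\cS_p(H)|\sim\bigl|B(H;\AGL_1(\FF_p))\bigr|\sim c_pH^{1+\frac{3}{p-1}}.
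    \]
\end{thm}

Thus the exponent $3+\epsilon$ in \eqref{eq:previous} is replaced by the true exponent, which tends to $1$ as $p\to\infty$.
The proof does not use Bombieri--Lang.
It requires $p_0$ to be very large, and says nothing about small primes such as $p=5$.

\subsection*{De Moivre polynomials}
Let $D_p(x,b)\in\ZZ[x,b]$ be the Dickson polynomial, defined by $D_p(w+b/w,b)=w^p+(b/w)^p$.
We call
\begin{equation}
\label{eq:demoivre}
    f(x)=D_p(x+c,b)-a,\qquad a,b,c\in\CC,
\end{equation}
a \emph{de Moivre polynomial}.
It is solved by $x=w+b/w-c$, where $w^{2p}-aw^p+b^p=0$.
Let $\cM_p(H)$ be the set of de Moivre polynomials in $B_p(H)$.
Theorem~\ref{thm:asymptotic} is deduced from the next result, which implies that almost every solvable equation of degree $p$ is of this form.

\begin{thm}
\label{thm:structure}
    For every prime $p\ge p_0$, as $H\to\infty$,
    \[
        |\cS_p(H)\setminus\cM_p(H)|\asymp H(\log H)^{p-1}.
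    \]
\end{thm}

The lower bound is attained by the polynomials defining a single cyclic field.
So, once the de Moivre polynomials are removed, all solvable fields together contribute no more, in order of magnitude, than this one field.

\subsection*{Methods}
As in \cite{LOT}, we count fields and then count the polynomials defining each field.
There are $\ll X^{3p^{-1/5}}$ solvable fields of degree $p$ and discriminant at most $X$ (Proposition~\ref{prop:fields}).
This is useful only when $X$ is far below the trivial bound $H^{2p-2}$.

Products over subsets of the roots were used in \cite{BP1} to restrict the splitting fields that can occur.
We use such products to bound the discriminant.
A subset of $\FF_p$ that is far from most of its images under the Galois group yields many linearly independent products of few roots.
Consequently the discriminant is $\ll H^{(\log p)^{11}}$, unless the vector of roots lies on a fixed algebraic set of dimension less than $p/(\log p)^2$.

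Siegel's lemma places the remaining vectors on few surfaces.
The classification of surfaces shows that these have large degree, so the determinant method \cite{BoP,HB} reduces the count to curves.
Only lines of polynomials contribute significantly, and these are described by theorems of Ritt \cite{Ritt} and Mazur \cite{Mazur}.

\subsection*{Organization}
Section~\ref{sec:actions} studies the action of $\AGL_1(\FF_p)$ on subsets, surfaces and curves.
Section~\ref{sec:fields} counts solvable fields, and Section~\ref{sec:polynomials} contains the estimates for polynomials.
Theorems~\ref{thm:asymptotic} and~\ref{thm:structure} are proved in Section~\ref{sec:proofs}.

\section{Group actions}
\label{sec:actions}

\subsection*{Definitions and notation}
Throughout, $p$ is a prime exceeding a suitable absolute constant, and $H\ge2$.
Implied constants may depend on $p$, and \emph{bounded} means bounded in terms of $p$.
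The letter $C$ denotes absolute constants.
The absolute value of the discriminant of a number field $K$ is denoted by $\Delta_K$.

Fix a transitive subgroup $G\le\AGL_1(\FF_p)$.
It is the semidirect product of the translation group $C_p$ and a cyclic group.
A nonidentity element of $G$ fixes at most one point.
Every nontrivial normal subgroup of $G$ contains $C_p$, and it is abelian only if it equals $C_p$.

Index the coordinates of $\CC^p$ by $\FF_p$.
For $z\in\CC^p$ and $g\in G$, set
\[
    z^g:=(z_{g(i)})_{i\in\FF_p},\qquad f_z(x):=\prod_{i\in\FF_p}(x-z_i).
\]

\subsection*{Subsets}
Put $\eta:=(\log p)^{-2}$ and $s:=\lceil2/\eta\rceil$.
Call $I\subset\FF_p$ \emph{small} if $\{0,1\}\subset I$ and $|I|\le(\log p)^6$.

\begin{lemma}
\label{lem:subsets}
    Let $B\subset\FF_p$ with $|B|\ge\eta p$.
    There is $A\subset B$ with the following property.
    For every $A'\subset\FF_p$ with $A'\cap B=A$, there is a small set $I$ such that at least $|G|/s$ of the sets $I\cap g^{-1}(A')$, $g\in G$, are distinct.
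\end{lemma}

\begin{proof}
    Say that distinct $g,h\in G$ \emph{overlap} if $J:=g^{-1}(B)\cap h^{-1}(B)$ has at least $\eta^2p/2$ elements.
    Among any $s$ distinct elements $g_1,\ldots,g_s$, two overlap.
    Indeed, by Cauchy--Schwarz,
    \[
        \sum_{k,l}\bigl|g_k^{-1}(B)\cap g_l^{-1}(B)\bigr|\ge s^2|B|^2/p,
    \]
    and the diagonal contribution $s|B|$ is at most half of the right-hand side.

    Let $g,h$ overlap, and consider the subsets $\{g(i),h(i)\}$ of $B$, for $i\in J$.
    All but at most one have two elements, and each meets at most two others.
    Hence they include at least $\eta^2p/7$ disjoint pairs.
    A uniformly random $A\subset B$ splits each of these pairs independently with probability $1/2$.
    By Hoeffding's inequality, it splits at least $\eta^2p/20$ of them, except with probability at most $\exp(-\eta^2p/C)$.
    There are fewer than $p^4$ pairs $(g,h)$, so one set $A$ does this for all overlapping pairs.

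    If $A'\cap B=A$, then $g^{-1}(A')$ and $h^{-1}(A')$ differ in at least $\eta^2p/20$ points whenever $g,h$ overlap.
    A random sample of $\lceil100\eta^{-2}\log p\rceil$ points misses a given set of that size with probability at most $p^{-5}$.
    So there is a small $I$ for which overlapping elements give different sets $I\cap g^{-1}(A')$.
    Each such set therefore occurs for fewer than $s$ elements $g$.
\end{proof}

For a small set $I$ and $z\in\CC^p$, define
\[
    M_I(z):=\Bigl(\prod_{i\in J}z_{g(i)}\Bigr)_{g\in G,\ J\subset I}.
\]
Let $Z_G\subset\CC^p$ be the algebraic set on which $M_I(z)$ has rank less than $|G|/s$ for every small $I$.

\begin{lemma}
\label{lem:rank-locus}
    $\dim Z_G<\eta p$.
\end{lemma}

\begin{proof}
    Otherwise there is $B\subset\FF_p$ with $|B|\ge\eta p$ such that the closure of $Z_G$ in $(\PP^1)^p$ projects onto $(\PP^1)^B$.
    Take $A$ as in Lemma~\ref{lem:subsets}.
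    The closure contains a point $((u_i:v_i))_i$ for which $A':=\{i:u_i=0\}$ satisfies $A'\cap B=A$.
    Take the corresponding set $I$, and put $P_g:=I\cap g^{-1}(A')$.

    The rank condition is closed, so the homogenized matrix with entries
    \[
        \prod_{i\in J}u_{g(i)}\prod_{i\in I\setminus J}v_{g(i)}
    \]
    has rank less than $|G|/s$.
    Its entry in row $h$ and column $I\setminus P_g$ is nonzero for $h=g$, and vanishes unless $P_h\subset P_g$.
    Choose one $g$ for each value of $P_g$, and order these by $|P_g|$.
    This gives an invertible triangular submatrix of size at least $|G|/s$, a contradiction.
\end{proof}

\subsection*{Invariant surfaces}

\begin{definition}
    An irreducible closed subvariety $Z\subset\CC^p$ of dimension $k\ge1$ is \emph{admissible} if it is $C_p$-stable and contains a point with distinct coordinates.
    Its stabilizer $G_Z\le G$ then acts faithfully on it.
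    With $\overline Z$ the closure in $(\PP^1)^p$, set
    \[
        m(Z):=\frac{\overline Z\cdot\OO(1,\ldots,1)^k}{|G_Z|}.
    \]
\end{definition}

The map $z\mapsto f_z$ extends to a finite morphism $(\PP^1)^p\to\PP^p$, under which $\OO(1)$ pulls back to $\OO(1,\ldots,1)$.
Hence, for general linear forms $t_1,\ldots,t_k$ in the coefficients of $f_z$,
\begin{equation}
\label{eq:degree}
    m(Z)=\bigl[\CC(Z)^{G_Z}:\CC(t_1,\ldots,t_k)\bigr].
\end{equation}

\begin{lemma}
\label{lem:surfaces}
    Every admissible surface has $m(Z)>10^4$.
\end{lemma}

\begin{proof}
    Suppose that $m:=m(Z)\le10^4$, and write $|G_Z|=pe$.
    The functions $z_i$ are nonconstant on $Z$.
    Algebraic dependence between them is a $C_p$-invariant equivalence relation on $\FF_p$.
    Since $p$ is prime and $\dim Z=2$, they are pairwise independent.
    Put $d_{ij}:=[\CC(Z):\CC(z_i,z_j)]$, so that $pem=\sum_{i\neq j}d_{ij}$.
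    The group $G_Z$ acts freely on ordered pairs of distinct points.
    Therefore $d_{ij}\le m$ and
    \begin{equation}
    \label{eq:e-large}
        e\ge(p-1)/m.
    \end{equation}

    Let $k_i$ be the algebraic closure of $\CC(z_i)$ in $\CC(Z)$, and let $X_i$ be the curve over $k_i$ with function field $\CC(Z)$.
    Then $[k_i:\CC(z_i)]\le m$, and each $z_j$ with $j\ne i$ has degree at most $m$ on $X_i$.
    At most $1+\log_2m$ of these functions suffice to generate $\CC(Z)$ over $k_i$, so $X_i$ has genus at most $C$.
    The stabilizer of $i$ in $G_Z$ has a subgroup of order at least $e/m$ that fixes $k_i$ pointwise, and this subgroup acts faithfully on $X_i$.
    By \eqref{eq:e-large} and Hurwitz's bound, $X_i$ has genus at most $1$.

    Thus $Z$ carries $p$ distinct fibrations with fibres of genus at most $1$.
    A surface of general type has no such fibration, and a surface of Kodaira dimension $1$ has only one.
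    If $Z$ is ruled, the fibres of one of these fibrations dominate the base, which therefore has genus at most $1$.
    Up to birational equivalence, three cases remain.

    Suppose that $Z$ is rational.
    Finite subgroups of the complex plane Cremona group have normal abelian subgroups of index at most $C$ \cite[Theorem~5.3]{Serre}.
    Hence $e\le C$, contrary to \eqref{eq:e-large}.

    Suppose that $Z$ is a K3 or Enriques surface.
    Then $C_p$ acts faithfully on a K3 surface, and so on its second integral cohomology, which has rank $22$.
    Hence $p\le23$.

    Suppose finally that $Z$ is abelian, bielliptic, or ruled over an elliptic curve.
    Its Albanese variety has dimension at most $2$, so a normal subgroup of $G_Z$ of index at most $C$ acts on it by translations.
    By \eqref{eq:e-large}, the commutator subgroup of this subgroup is $C_p$.
    So $C_p$ acts trivially on the Albanese variety.
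    This excludes abelian surfaces, and otherwise $C_p$ acts faithfully on the generic Albanese fibre.
    In the bielliptic case it acts through translation by a point of order $p$ fixed by the monodromy.
    This is impossible, since the monodromy contains a nontrivial automorphism of the elliptic curve, whose fixed points have order at most $3$.
    In the ruled case, a generator of $C_p$ has multipliers $\zeta^{\pm1}$ at its two fixed points on the fibre, for a primitive $p$-th root of unity $\zeta$.
    Conjugation by $G_Z$ preserves this pair, so $e\le2$, again contrary to \eqref{eq:e-large}.
\end{proof}

\subsection*{Invariant curves}

\begin{definition}
    A \emph{special line} is a set $\{g_1+tg_2:t\in\CC\}$, where $g_1\in\QQ[x]$ is monic of degree $p$, $g_2\in\ZZ[x]$ is primitive of degree less than $p$, and $\pi:=g_1/g_2$ satisfies
    \begin{equation}
    \label{eq:special}
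        \pi\bigl(\mu(w+\varepsilon w^{-1})\bigr)=\nu(w^p+\varepsilon w^{-p})
    \end{equation}
    for some $\varepsilon\in\{0,1\}$ and M\"obius transformations $\mu,\nu$ over $\overline\QQ$.
\end{definition}

\begin{lemma}
\label{lem:curves}
    Let $Z$ be an admissible curve with $m(Z)=1$.
    Then the polynomials $f_z$, $z\in Z$, lie on a line.
    If this line contains two integer polynomials, it is special.
\end{lemma}

\begin{proof}
    By \eqref{eq:degree}, the image of $Z$ is a line $\{g_1+tg_2\}$, and $\CC(Z)$ is the splitting field of $g_1+tg_2$ over $\CC(t)$, with group $G_Z$.
    Thus $\pi=g_1/g_2$ has degree $p$ and monodromy group $G_Z$.
    If the line contains two integer polynomials, we may take $g_1,g_2\in\ZZ[x]$ with $g_2$ primitive.

    We recall Ritt's classification \cite{Ritt}.
    A branch cycle of order $p$ has index $p-1$, and one of order $n\mid p-1$ has index $(p-1)(1-1/n)$.
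    The indices sum to $2p-2$, so the orders are
    \[
        (p,p),\quad(2,2,p),\quad(2,2,2,2),\quad(3,3,3),\quad(2,4,4)\quad\text{or}\quad(2,3,6).
    \]
    In the last four cases the Galois closure has genus $1$, and $C_p$ acts on it by translations.
    This attaches to $\pi$, canonically, an elliptic curve with a subgroup of order $p$.
    As $\pi\in\QQ(x)$, we obtain a noncuspidal rational point of $X_0(p)$.
    By Mazur \cite{Mazur}, there is none for $p>163$.
    In the first two cases the Galois closure is $\PP^1$ with the standard cyclic or dihedral action, which gives \eqref{eq:special}.
\end{proof}

\section{Counting solvable fields}
\label{sec:fields}

Lemke Oliver \cite{LO} showed that solvable fields of any fixed degree and discriminant at most $X$ number $O(X^{14})$.
We need an exponent that decays with $p$.

\begin{prop}
\label{prop:fields}
    The number of fields $K$ of degree $p$ with solvable Galois closure and $\Delta_K\le X$ is $\ll X^{3p^{-1/5}}$.
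\end{prop}

\subsection*{Definitions and notation}
Let $\psi:\Gal(\overline\QQ/\QQ)\to\FF_p^\times$ be a character.
Let $E$ be its image, $e:=|E|$, and $F$ the cyclic field that it cuts out.
For $j\in E$, let $\sigma_j\in\Gal(F/\QQ)$ be the element with $\psi(\sigma_j)=j$.
Put $N:=e\prod_{q\mid\Delta_F}q$, the product being over primes.
The different of $F$ divides $N$, so $\Delta_F\le N^e$.

Let $S_\psi\le F^\times/F^{\times p}$ consist of the classes of those $\beta$ for which $(\beta)$ is the $p$-th power of a fractional ideal and $\sigma_j(\beta)\in\beta^jF^{\times p}$ for all $j\in E$.
Put $R:=|S_\psi|$.
We shall prove that
\begin{equation}
\label{eq:selmer}
    R\ll N^{p^{4/5}}.
\end{equation}
Bounding $R$ by the class number gives $R\ll\Delta_F\le N^e$.
So, in proving \eqref{eq:selmer}, we may assume that $e>p^{4/5}$ and that $N$ is large in terms of $p$.
In particular, $F$ contains no primitive $p$-th root of unity.

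Set
\[
    \cI:=\Bigl\{n\in\ZZ^E:\sum_{j\in E}jn_j=0\text{ in }\FF_p\Bigr\},\qquad x^n:=\prod_{j\in E}x_j^{n_j},
\]
and write $|n|:=\sum_jn_j$ for $n\ge0$.
Let $\beta$ represent a class of $S_\psi$, with $(\beta)=\mathfrak a^p$.
For $n\in\cI$, the element $\prod_j\sigma_j(\beta)^{n_j}$ has a unique $p$-th root in $F$.
These roots define a homomorphism on $\cI$, which has exactly $p$ extensions to a homomorphism $\ZZ^E\to\overline\QQ^\times$.
Hence
\[
    U_\beta:=\{u\in(\overline\QQ^\times)^E:\ u_j^p=\sigma_j(\beta)\text{ for }j\in E,\ u^n\in F\text{ for }n\in\cI\}
\]
is a single orbit under the maps $(u_j)\mapsto(\zeta^ju_j)$ with $\zeta^p=1$.
The twisted Galois action $(\sigma*u)_j:=\sigma(u_{j/\psi(\sigma)})$ preserves $U_\beta$, and is affine when $U_\beta$ is identified with $\FF_p$.
Therefore any subgroup acting through a quotient of order prime to $p$ has a fixed point in $U_\beta$.

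Let $V\subset\CC^E$ be the real subspace fixed by the twisted action of complex conjugation, with its Euclidean norm.
Choose $u\in U_\beta\cap V$ and set
\[
    \Lambda_\beta:=\{(u_j\sigma_j(\gamma))_{j\in E}:\gamma\in\mathfrak a^{-1}\}.
\]
This is a lattice in $V$ of covolume $\Delta_F^{1/2}$.
For $x\in\Lambda_\beta$, the numbers $x_j^p$ are the conjugates of an element of $\OO_F$, so $|x|\ge1$ if $x\neq0$.
Moreover, for $n\in\cI$ with $n\ge0$ and $i\in E$,
\begin{equation}
\label{eq:monomials}
    x^n\in\OO_F,\qquad\sigma_i(x^n)=\prod_{j\in E}x_{ij}^{n_j}.
\end{equation}
Since the different divides $N$, the dual lattice satisfies
\begin{equation}
\label{eq:dual}
    N\overline{\Lambda_\beta^*}\subset\Lambda_{1/\beta},
\end{equation}
where the bar is complex conjugation and $\Lambda_{1/\beta}$ is formed using $u^{-1}$.

\subsection*{Distribution of the lattices}

\begin{lemma}
\label{lem:separation}
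    Let $\beta,\beta'$ represent distinct classes of $S_\psi$.
    If $x\in\Lambda_\beta$ and $x'\in\Lambda_{\beta'}$ are nonzero and have norm at most $Y$, then $|x-x'|\gg Y^{-5}$.
\end{lemma}

\begin{proof}
    The nontrivial additive character sums over $E$ have absolute value at most $\sqrt p$.
    So for $y\in\FF_p^\times$, the equation $j_1+j_2=yj_3$ has at least $e^3/p-e\sqrt p>0$ solutions in $E$.
    Hence there is a vector $n(y)\ge0$ with $|n(y)|=2$ and $\sum_jjn(y)_j=y$.
    Put $n(0):=0$.

    Let $\cI_0$ be generated by the $n\in\cI$ with $n\ge0$ and $|n|\le6$.
    If $n\ge0$, $|n|\le4$ and $\sum_jjn_j=y$, then $n\equiv-n(-y)\equiv n(y)$ modulo $\cI_0$.
    Thus $y\mapsto n(y)$ is a surjective homomorphism $\FF_p\to\ZZ^E/\cI_0$, and $\cI_0=\cI$.

    Suppose that $|x-x'|$ is less than a small constant times $Y^{-5}$.
    By \eqref{eq:monomials}, for each of the above generators $n$, all conjugates of $x^n-x'^n\in\OO_F$ have absolute value less than $1$.
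    Hence $x^n=x'^n$ for all $n\in\cI$.
    In particular $x_1^p=x_1'^p$, so $\beta$ and $\beta'$ have the same class.
\end{proof}

Fix one lattice $\Lambda_\beta$ for each class of $S_\psi$, and put $T:=N^{\sqrt e}$.

\begin{lemma}
\label{lem:cluster}
    Let $d$ be a bounded positive integer.
    There exist $z\in V$, a linear map $A:\RR^e\to V$ with orthogonal columns of lengths $a_1,\ldots,a_e$, and a finite set $\mathcal Y\subset\RR^e$ of vectors of bounded norm, such that:
    \begin{enumerate}
        \item $|z|\ll T$, $N^{-3}\le a_k\le N^5$, and $\prod_ka_k\ll\Delta_F^{1/2}/R$;
        \item $z+Ay\in\bigcup_\beta\Lambda_\beta$ for every $y\in\mathcal Y$;
        \item no nonzero complex polynomial of degree at most $d$ vanishes on $\mathcal Y$.
    \end{enumerate}
\end{lemma}

\begin{proof}
    For a large bounded $\kappa$, property (3) holds for any set having a point within distance $1$ of every point of the grid $\mathcal G:=\kappa\{0,\ldots,d\}^e$.

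    Let $\omega\neq0$ be a real Schwartz function on $\RR^e\cong V$ with compactly supported Fourier transform.
    Let $w$ be the probability density proportional to $\omega^2$.
    For large $\lambda$, a positive multiple $\phi$ of $(1-|y|^2)\omega(\lambda y)^2$ has integral $1$.
    Both $\widehat w$ and $\widehat\phi$ have compact support, and $\phi\le0$ outside the unit ball.

    Let $\epsilon>0$ be small in terms of $p$, and put $l:=\lfloor e/2\rfloor$.
    Set $a_k:=a$ for $k\le l$ and $a_k:=N^{-3}$ for $k>l$, where $a$ is determined by $\prod_ka_k=\Delta_F^{1/2}/(\epsilon R)$.
    Since $1\le R\ll N^e$ and $1\le\Delta_F\le N^e$, we have $1\le a\le N^5$.
    Choose the directions of the columns of $A$ to be a uniformly random orthonormal frame.
    Independently, choose $z$ with density $T^{-e}w(z/T)$.
    By Poisson summation,
    \[
        \Phi(z):=\epsilon R\sum_\beta\sum_{x\in\Lambda_\beta}\phi\bigl(A^{-1}(z-x)\bigr)
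        =R+\sum_\beta\sum_{0\neq\xi\in\Lambda_\beta^*}\widehat\phi(A^{\mathsf T}\xi)\exp(2\pi i\langle\xi,z\rangle).
    \]

    The frequencies that occur satisfy $1/N\le|\xi|\ll N^3$.
    By \eqref{eq:dual} and Lemma~\ref{lem:separation}, the frequencies of two distinct terms differ by $\gg N^{-21}$.
    As $T\ge N^{22}$ and $\widehat w$ has compact support, distinct terms are orthogonal as functions of $z$.

    For fixed $\xi$, the condition $\widehat\phi(A^{\mathsf T}\xi)\neq0$ requires $l$ coordinates of $\xi$ in the random frame to be $O(1/a)$.
    This has probability $\ll(a|\xi|)^{-l}$.
    The nonzero vectors of $\Lambda_\beta$ have norm at least $1$, so by transference the successive minima of $\Lambda_\beta^*$ are bounded.
    Hence $\Lambda_\beta^*$ has $\ll\Delta_F^{1/2}r^e$ vectors of norm at most $r$, for $r\ge1$.
    Summing dyadically, the expected number of frequencies from $\Lambda_\beta^*$ is
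    \[
        \ll\Delta_F^{1/2}a^{-l}\bigl(N^l+N^{3(e-l)}\bigr)\ll\epsilon R.
    \]

    It follows that $\mathbb E|\Phi(z+Av)-R|^2\ll\epsilon R^2$ for each $v\in\mathcal G$, with an implied constant independent of $\epsilon$.
    For small $\epsilon$, Chebyshev's inequality gives $A$ and $z$ with $|z|\ll T$ and $\Phi(z+Av)>0$ for all $v\in\mathcal G$.
    Each of these inequalities supplies a lattice point $z+Ay$ with $|y-v|\le1$.
\end{proof}

\subsection*{An interpolation determinant}
Let $d$ be large in terms of $p$.
Let $M$ be the number of $n\in\cI$ with $n\ge0$ and $|n|\le d$.
Since $\cI$ has index $p$ in $\ZZ^e$, we have $M\ge d^e/(2p\,e!)$.

\begin{lemma}
\label{lem:weights}
    Let $\tau_1,\ldots,\tau_e\in[-5,5]$ have mean $\overline\tau$.
    For every set $\mathcal N\subset\ZZ_{\ge0}^e$ of size $M$,
    \[
        \sum_{n\in\mathcal N}\sum_{k=1}^e(\sqrt e+\tau_k)n_k\ge dM(\sqrt e+\overline\tau-\delta),\qquad\delta:=\frac{C\log p}{\sqrt e}.
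    \]
\end{lemma}

\begin{proof}
    Put $\ell_k:=\sqrt e+\tau_k$.
    Among subsets of the positive orthant of volume $M$, the integral of $\sum_k\ell_ky_k$ is smallest for a simplex.
    Apply this to the union of the cubes $n+[0,1]^e$, $n\in\mathcal N$.
    It shows that the left-hand side is at least
    \[
        \frac{e}{e+1}M\Bigl(e!\,M\prod_k\ell_k\Bigr)^{1/e}-\frac M2\sum_k\ell_k.
    \]
    Here $(\prod_k\ell_k)^{1/e}\ge\sqrt e+\overline\tau-C/\sqrt e$ and $\frac e{e+1}(e!\,M)^{1/e}\ge d(1-C\log p/e)$.
    The last term is negligible for large $d$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:selmer}]
    Take $z,A,\mathcal Y$ from Lemma~\ref{lem:cluster}.
    By (3), there are $M$ points $x=z+Ay$, $y\in\mathcal Y$, such that $\cD:=\det(x^n)\neq0$, where $n$ runs over the exponents counted by $M$.
    By \eqref{eq:monomials}, the entries are algebraic integers and Galois conjugation permutes the columns.
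    Hence $\cD^2\in\ZZ$.

    We first bound $\cD$ from above.
    Write $a_k=N^{-\tau_k}$.
    In $(z+Ay)^n$, the coefficient of $y^m$ is $\ll T^dN^{-\sum_k(\sqrt e+\tau_k)m_k}$.
    By Cauchy--Binet and Lemma~\ref{lem:weights},
    \begin{equation}
    \label{eq:det-upper}
        |\cD|^{1/dM}\ll N^{\delta-\overline\tau}\ll N^\delta\Delta_F^{1/2e}R^{-1/e}.
    \end{equation}

    Next let $q\neq p$ be a prime dividing $\Delta_F$, and extend the $q$-adic valuation $v$ to $\overline\QQ$.
    The coordinates of the elements of $U_\beta$ generate extensions of $F$ unramified above $q$.
    So the inertia group of $v$ acts on $U_\beta$ through a subgroup of $E$, and has a fixed point $u'$.
    Replacing $u$ by $u'$ in each row does not change the entries of $\cD$.
    We may thus assume that the integral vectors $x$ are fixed by the twisted action of inertia.

    Let $\Omega:=(\sigma_j(\gamma_k))_{j,k}$ for an integral basis $(\gamma_k)$ of $F$.
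    Then $x=\Omega t$, where $t$ has entries in the maximal unramified extension of $\QQ_q$.
    These entries are integral, because $\OO_F$ remains a maximal order after unramified base change.
    Let $\pi_1,\ldots,\pi_e$ be the elementary divisors of $\Omega$ at $v$.
    We have $\sum_kv(\pi_k)=v(\Delta_F)/2$, and $0\le v(\pi_k)\le v(N)$ since $N\Omega^{-1}$ is integral.
    In Smith coordinates, each $x^n$ is a polynomial of degree at most $d$, with integral coefficients, in $\pi_1t_1',\ldots,\pi_et_e'$, where $t'$ is integral.
    Apply Cauchy--Binet and Lemma~\ref{lem:weights} with $\tau_k=v(\pi_k)/v(N)$.
    The exponents that occur have degree at most $d$, so
    \[
        \frac{v(\cD)}{dM}\ge\frac{v(\Delta_F)}{2e}-\delta v(N).
    \]
    The $p$-part of $\Delta_F$ is bounded, and hence $|\cD|^{1/dM}\gg N^{-\delta}\Delta_F^{1/2e}$.
    With \eqref{eq:det-upper}, this gives $R\ll N^{2e\delta}\le N^{p^{4/5}}$.
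\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fields}]
    The Galois action on the embeddings of $K$ has the form $i\mapsto\chi(\sigma)i+c(\sigma)$ on $\FF_p$.
    Thus $K$ is determined up to isomorphism by $\chi$ and the class of $c$ in $H^1(\QQ,\FF_p(\chi))$.
    Let $\psi$ be the quotient of the cyclotomic character by $\chi$, and let $F$ be the corresponding field.
    Since $p\nmid[F:\QQ]$, restriction and Kummer theory embed this cohomology group in the $\psi$-eigenspace of $F^\times/F^{\times p}$.
    Let $\beta$ be the image of $c$.

    Let $Q$ be the product of the primes dividing $p\Delta_K$.
    A nontrivial subgroup of $\AGL_1(\FF_p)$ has at most $(p+1)/2$ orbits.
    So every ramified prime divides $\Delta_K$ at least $(p-1)/2$ times, and $Q\ll X^{2/(p-1)}$.

    The character $\psi$ is unramified outside $Q$, and the valuations of $\beta$ outside $Q$ are divisible by $p$.
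    Given $Q$, there are $O(Q)$ choices for $\psi$ and the valuations of $\beta$ modulo $p$, since each prime factor of $Q$ allows boundedly many.
    These data determine $\beta$ modulo $S_\psi$.
    As $N\le pQ$, the bound \eqref{eq:selmer} gives $O(Q^{1+p^{4/5}})$ fields for each $Q$.
    Summing over $Q$ proves the proposition.
\end{proof}

\section{Counting polynomials}
\label{sec:polynomials}

\subsection*{Definitions and notation}
Let $\cA_G(H)$ be the set of $\alpha\in\CC^p$ such that $f_\alpha\in\cS_p(H)$ and the Galois group permutes the coordinates of $\alpha$ exactly as $G$ does.
The conjugates of $\alpha$ are then the vectors $\alpha^g$, $g\in G$.
Every element of $\cS_p(H)$ arises in this way from some transitive $G\le\AGL_1(\FF_p)$.
By Landau's inequality,
\begin{equation}
\label{eq:landau}
    \prod_{i\in\FF_p}\max(1,|\alpha_i|)\ll H.
\end{equation}

A \emph{$\QQ$-set} is an algebraic subset of $\CC^p$ cut out by rational polynomials of bounded degree.
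No condition is placed on their coefficients.
By B\'ezout's theorem, its irreducible components over $\CC$ are bounded in number and degree.

\subsection*{Polynomials defining few fields}
The first lemma combines Proposition~\ref{prop:fields} with a variant of \cite[Theorem~2.1]{LOT}.
The multiplication of short vectors is as in \cite[Theorem~3.1]{BSTTTZ}.

\begin{lemma}
\label{lem:few-fields}
    Given any $O(H^{1/10})$ fields of degree $p$, the number of $f\in\cS_p(H)$ with a root in one of them is $\ll H(\log H)^{p-1}$.
\end{lemma}

\begin{proof}
    Fix a field $K$.
    By \eqref{eq:landau}, the roots $\gamma\in\OO_K$ in question lie in $O((\log H)^{p-1})$ boxes $|\sigma(\gamma)|\le T_\sigma$, where $\sigma$ runs over the embeddings, $T_{\overline\sigma}=T_\sigma$ and $\prod_\sigma T_\sigma\asymp H$.
    Let $\lambda_1\le\cdots\le\lambda_p$ be the successive minima of $\OO_K$ for one such box.
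    Taking norms gives $\lambda_1\gg H^{-1/p}$.

    Put $j:=(p+1)/2$, and let $U\subset K$ be spanned by vectors attaining the first $j$ minima.
    For $\gamma\neq0$, the form $\operatorname{Tr}(\gamma xy)$ is nondegenerate, so it does not vanish on $U\times U$.
    Hence the pairwise products of these vectors span $K$.
    Therefore $\Delta_K^{1/2}\ll\lambda_j^{2p}H^2$, that is, $\lambda_j\gg H^{-1/p}\Delta_K^{1/4p}$.

    If exactly $k$ minima are at most $1$, the box contains $\ll(\lambda_1\cdots\lambda_k)^{-1}$ elements of $\OO_K$.
    This is $\ll H^{9/10}$ for $k\le9p/10$, and $\ll H\Delta_K^{-1/10}$ otherwise.
    By Proposition~\ref{prop:fields}, the sum of $\Delta_K^{-1/10}$ over all solvable $K$ converges.
    Summing over the boxes and fields gives the result.
\end{proof}

For $\QQ$-subspaces $U,W$ of a number field, let $UW$ be the span of their products.
We use the linear Kneser theorem of \cite{HLX}.

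\begin{thm}[Hou--Leung--Xiang]
\label{thm:kneser}
    Let $U,W$ be nonzero $\QQ$-subspaces of a number field $L$, and let $k$ be the subfield $\{x\in L:xUW\subset UW\}$.
    Then $\dim UW\ge\dim U+\dim W-\dim k$.
\end{thm}

\begin{prop}
\label{prop:discriminant}
    If $\alpha\in\cA_G(H)\setminus Z_G$, then $\Delta_{\QQ(\alpha_0)}\ll H^{(\log p)^{11}}$.
\end{prop}

\begin{proof}
    Let $L=\QQ(\alpha_0,\alpha_1)$ be the splitting field.
    Choose a small $I$ such that $M_I(\alpha)$ has rank at least $|G|/s$.
    The products $\prod_{i\in J}\alpha_i$, $J\subset I$, span a $\QQ$-subspace $W\subset L$ of dimension at least $|G|/s$, which contains $1,\alpha_0,\alpha_1$.

    Let $U\supset W$ be a subspace with $UU\neq L$, and let $k$ be the stabilizer of $UU$.
    Then $k\neq L$, so $kU\neq k$ and $\dim kU\ge2\dim k$.
    Theorem~\ref{thm:kneser}, applied to two copies of $kU$, gives $\dim UU\ge\frac32\dim U$.
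    By repeated squaring, $W^\ell=L$ for some $\ell\le2s^2$.

    Thus $L$ has a basis of monomials in the $\alpha_i$, $i\in I$, of degree at most $\ell$ in each variable.
    By \eqref{eq:landau},
    \[
        \Delta_L^{1/2}\ll\prod_{g\in G}\prod_{i\in I}\max(1,|\alpha_{g(i)}|)^\ell\ll H^{\ell|I||G|/p}.
    \]
    Finally, $\Delta_{\QQ(\alpha_0)}\le\Delta_L^{p/|G|}$ and $2\ell|I|\le(\log p)^{11}$.
\end{proof}

\subsection*{Reduction of the dimension}

\begin{lemma}
\label{lem:siegel}
    Let $Z$ be a $\QQ$-set of dimension at most $k$, and let $r,\ell\le p$ be positive integers with $(\ell+1)^r\ge2p^2$.
    Then $\cA_G(H)\cap Z$ is covered by $O(H^{4kr\ell/p})$ $\QQ$-sets of dimension less than $r$.
\end{lemma}

\begin{proof}
    Give $\PP^1(\CC)$ the chordal metric, and let $\rho$ be a small constant times $H^{-2r\ell/p}$.
    In $\PP^1(\CC)^p$, the set $Z$ is semialgebraic, of bounded complexity and of real dimension at most $2k$.
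    It is therefore covered by $O(\rho^{-2k})$ sets of diameter at most $\rho$ \cite[Corollary~5.7]{YC}.
    Fix one of these sets, and a point $\alpha\in\cA_G(H)$ in it.

    For each $I\subset\FF_p$ of size $r$, we seek a nonzero $\phi_I\in\ZZ[z_i:i\in I]$ of partial degrees at most $\ell$, with $\phi_I(\alpha)=0$.
    This is one linear equation over a field of degree $|G|$, in at least $2|G|$ rational unknowns.
    Its absolute multiplicative Weil height is $\ll H^{r\ell/p}$ by \eqref{eq:landau}.
    In this situation, the relative Siegel lemma \cite[Theorem~2.9.19]{BG} gives a solution whose height is at most a bounded multiple of the height of the equation.
    Thus $H(\phi_I)\ll H^{r\ell/p}$.

    Let $\beta\in\cA_G(H)$ lie in the same set.
    For $g\in G$, the point $\beta^g$ is within distance $\rho$ of the zero $\alpha^g$ of $\phi_I$.
    Hence
    \[
        |\phi_I(\beta^g)|\ll\rho H(\phi_I)\prod_{i\in I}\max(1,|\beta_{g(i)}|)^\ell.
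    \]
    The norm of the algebraic integer $\phi_I(\beta)$ is therefore $\ll(\rho H^{2r\ell/p})^{|G|}$.
    By the choice of $\rho$, it vanishes.
    So $\beta$ lies on the common zero set of the $\phi_I$.
    No $r$ coordinates are algebraically independent on a component of this set, so its dimension is less than $r$.
\end{proof}

\begin{lemma}
\label{lem:components}
    Let $Z$ be a $\QQ$-set.
    There are $O(1)$ fields, and $O(1)$ admissible varieties contained in $Z$, each a component of a $\QQ$-set, with the following property.
    Every $\alpha\in\cA_G(H)\cap Z$ lies on one of the varieties, or $\QQ(\alpha_0)$ is one of the fields.
\end{lemma}

\begin{proof}
    We use induction on $\dim Z$.
    If $\alpha\in\cA_G(H)\cap Z$, then all its conjugates lie on $Z$.
    Replacing $Z$ by the intersection of its translates, we may assume that it is $G$-stable.
    Points on two components lie on a $\QQ$-set of smaller dimension, and are handled by induction.

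    The components of $Z$ are defined over a Galois number field $k$ of bounded degree, which has $O(1)$ subfields.
    Suppose that $\alpha$ lies on exactly one component $Z'$ and that $\alpha_0\notin k$.
    The image of $\Gal(\overline\QQ/k)$ in $G$ is a nontrivial normal subgroup, so it contains $C_p$.
    Hence $\alpha^g\in Z'$ for all $g\in C_p$.
    Every $C_p$-translate of $Z'$ is thus a component through $\alpha$, and equals $Z'$.
    As $Z'$ contains $p$ distinct conjugates of $\alpha$, it is admissible.
\end{proof}

The following is \cite[Theorem~15]{HB}.

\begin{thm}[Heath-Brown]
\label{thm:hb}
    Let $P\in\ZZ[x_1,\ldots,x_{k+1}]$ be absolutely irreducible of degree $d$, let $\epsilon>0$, and let $B_1,\ldots,B_{k+1}\ge2$.
    Let $T$ be the largest value at $(B_i)$ of a monomial occurring in $P$.
    There are
    \[
        O_{k,d,\epsilon}\Bigl(T^\epsilon(\log2H(P))^{2k-1}\exp\Bigl\{k\Bigl(\frac{\prod_i\log B_i}{\log T}\Bigr)^{1/k}\Bigr\}\Bigr)
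    \]
    integer polynomials of degree $O_{k,d,\epsilon}(1)$, coprime to $P$, such that every integer zero of $P$ with $|x_i|\le B_i$ is a zero of one of them.
\end{thm}

\begin{lemma}
\label{lem:determinant}
    Let $Z$ be an admissible component of a $\QQ$-set, of dimension $k\in\{1,2\}$, and put $m:=m(Z)$.
    Then $\cA_G(H)\cap Z$ is covered by $O(H^{km^{-1/k}+1/100})$ $\QQ$-sets of dimension less than $k$.
\end{lemma}

\begin{proof}
    Choose $t_1,\ldots,t_k$ as in \eqref{eq:degree}.
    The restrictions of the $G$-invariant polynomials generate the field $\CC(Z)^{G_Z}$.
    So a general linear combination $y$ of fixed generators of $\ZZ[z]^G$ has degree $m$ over $\CC(t_1,\ldots,t_k)$.
    Since $Z$ has bounded degree, all these linear combinations can be taken with bounded integer coefficients.
    Let $P(t,y)=0$ be the irreducible relation between them on $Z$.
    It has bounded degree, and degree $m$ in $y$.
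    Each $\alpha\in\cA_G(H)\cap Z$ gives an integer zero of $P$ with $|t_i|\ll H$ and $|y|\le Y:=H^{O(1)}$.

    Consider the space of polynomials of degree at most $\deg P$ vanishing at these integer points.
    It is defined over $\QQ$ and contains $P$.
    If its dimension exceeds $1$, it contains an integer polynomial coprime to $P$.
    Otherwise, by Cramer's rule, $P$ can be scaled to an integer polynomial of height $H^{O(1)}$, and Theorem~\ref{thm:hb} applies with $Y^m\le T\le H^{O(1)}$.
    Either way, we obtain $O(H^{km^{-1/k}+1/100})$ auxiliary polynomials.
    Each pulls back to an integer polynomial of bounded degree that does not vanish identically on $Z$.
    Its zeros on $Z$ and on the Galois conjugates of $Z$ form a $\QQ$-set of dimension less than $k$.
\end{proof}

\subsection*{Special lines}

\begin{lemma}
\label{lem:lines}
    The special lines that contain at least two elements of $B_p(H)$ contain in total $O(H)$ elements of $B_p(H)\setminus\cM_p(H)$.
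\end{lemma}

\begin{proof}
    If $g_2$ is constant, then $\pi$ is totally ramified at $\infty$.
    We may then take $\mu$ and $\nu$ in \eqref{eq:special} to be affine, so the line consists of de Moivre polynomials.

    We claim that there are $O(Y^{C/p})$ special lines with $g_2$ nonconstant and $H(g_2)\le Y$.
    The fibre $\pi^{-1}(\infty)$ consists of $\infty$ and the roots of $g_2$, so it is not a single point.
    By \eqref{eq:special}, it is the multiset $\{\varphi(\zeta):\zeta^p=1\}$, where
    \[
        \varphi(w):=\mu\bigl(w_0w+\varepsilon(w_0w)^{-1}\bigr)
    \]
    for some $w_0\in\overline\QQ^\times$.
    Let $h$ be the absolute logarithmic Weil height, with $h(\infty)=0$.
    Landau's inequality for $g_2$ gives $\sum_\zeta h(\varphi(\zeta))\le\log Y+O(1)$.
    So five of the terms have sum at most $\frac5p\log Y+O(1)$.
    The function $\varphi$ has degree $1+\varepsilon\le2$, and these five values determine its coefficient vector up to scaling, through linear equations.
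    By Cramer's rule, this vector has height at most $\frac5p\log Y+O(1)$.

    If $\varepsilon=0$, the line is determined by the set $\{\varphi(0),\varphi(\infty)\}$ of totally ramified points of $\pi$.
    If $\varepsilon=1$, it is determined by the totally ramified point $\varphi(\infty)$ and the set $\{\mu(2),\mu(-2)\}$.
    This set consists of the unramified points in the ramified fibres of $\pi$, and is also the set of critical values of $\varphi$.
    Since $\pi\in\QQ(x)$, all these points have degree at most $2$ over $\QQ$.
    Their heights are at most $\frac Cp\log Y+O(1)$, which proves the claim.

    Two integer polynomials on the line differ by an integer multiple of $g_2$.
    So a line containing two elements of $B_p(H)$ contains $O(H/H(g_2))$ of them.
    Summing over dyadic ranges of $H(g_2)$ gives $O(H)$.
\end{proof}

\subsection*{De Moivre polynomials}

\begin{prop}
\label{prop:demoivre}
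    We have $|\cM_p(H)|\sim c_pH^{1+3/(p-1)}$.
    All but $o(|\cM_p(H)|)$ of these polynomials lie in $B(H;\AGL_1(\FF_p))$.
\end{prop}

\begin{proof}
    Let $f\in\ZZ[x]$ be as in \eqref{eq:demoivre}.
    Its coefficients of $x^{p-1}$ and $x^{p-2}$ are $pc$ and $\binom p2c^2-pb$.
    Hence $f$ determines $(a,b,c)$, and $b,c\in\ZZ[1/p]$.
    Moreover,
    \begin{equation}
    \label{eq:derivative}
        f'(x)=p\prod_{j=1}^{(p-1)/2}\bigl((x+c)^2-\kappa_jb\bigr),\qquad\kappa_j:=4\cos^2(\pi j/p),
    \end{equation}
    where the $\kappa_j$ are distinct algebraic units.
    If $b$ or $c$ were not $p$-integral, each quadratic factor would have $p$-adic Gauss norm at least $p$, and $f'$ would not be integral.
    So $f\in\ZZ[x]$ if and only if $a,b,c\in\ZZ$.

    For $1\le i<p$, let $P_i(b,c)$ be the coefficient of $x^{p-i}$ in $f$.
    It is homogeneous of weight $i$ when $b,c$ have weights $2,1$.
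    Each pair $(b,c)\in\ZZ^2$ with all $|P_i|\le H$ allows $2\lfloor H\rfloor+1$ values of $a$.
    To count these pairs, put $Y:=H^{1/(p-1)}$ and fix $T\ge1$.

    By \eqref{eq:derivative}, the only common zero of $P_{p-1}=f'(0)$ and $P_{p-2}=f''(0)/2$ is $b=c=0$.
    Hence $|c|\ll H^{1/(p-2)}$.
    For $c\neq0$, the condition $|P_{p-1}|\le H$ places $b$ within $O(H|c|^{3-p})$ of some $c^2/\kappa_j$.
    So the pairs with $|c|>TY$ number
    \[
        \ll T^{4-p}Y^3+H^{1/(p-2)}=T^{4-p}Y^3+o(Y^3).
    \]
    The same estimate shows that $c_p$ is finite.
    If $|c|\le TY$ and $|P_{p-1}|\le H$, then $b\ll_TY^2$, and the other conditions hold for large $H$.
    The number of these pairs is asymptotic to $Y^3$ times the area of $\{|P_{p-1}|\le1,\ |c|\le T\}$.
    Letting $T\to\infty$ gives the asymptotic formula.

    For the last assertion, fix $b,c$ and let $q>10$ be prime.
    Suppose that $q\equiv1\pmod p$ and $a\equiv t+b^p/t\pmod q$, where $t\in\FF_q^\times$ is not a $p$-th power.
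    A root $w$ of $w^p=t$ has degree $p$ over $\FF_q$, and hence so does $w+b/w$.
    Thus $f$ is irreducible modulo $q$.

    Suppose instead that $q$ is a primitive root modulo $p$ and $a\equiv w^p+(b/w)^p\pmod q$, where $w\in\FF_q^\times$ and $w^2\neq b$.
    The roots $\zeta w+b/(\zeta w)-c$, with $\zeta^p=1$, are then distinct, and Frobenius acts on them as a $(p-1)$-cycle.

    Each of the two conditions holds for at least $q/3$ residues $a$.
    Use $k$ primes of each kind.
    Uniformly in $b,c$, all but a proportion $2(2/3)^k+o(1)$ of the values of $a$ give a transitive Galois group containing a $(p-1)$-cycle.
    This group is solvable, so it is $\AGL_1(\FF_p)$.
    Now let $k\to\infty$.
\end{proof}

\section{Proof of main results}
\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
    For the upper bound, it suffices to fix $G$ and count the $\alpha\in\cA_G(H)$ with $f_\alpha\notin\cM_p(H)$.

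    First consider the points outside $Z_G$.
    By Propositions~\ref{prop:fields} and~\ref{prop:discriminant}, the number of fields $\QQ(\alpha_0)$ that occur is
    \[
        \ll H^{3p^{-1/5}(\log p)^{11}}\le H^{1/10}.
    \]
    By Lemma~\ref{lem:few-fields}, these points contribute $O(H(\log H)^{p-1})$.

    Next consider the points on $Z_G$, which is a $\QQ$-set of dimension less than $p/(\log p)^2$ by Lemma~\ref{lem:rank-locus}.
    Apply Lemma~\ref{lem:siegel} with $\ell=1$ and $r=\lceil\log_2(2p^2)\rceil$.
    This gives $O(H^{C/\log p})$ $\QQ$-sets of dimension at most $C\log p$.
    Apply it again to each of these, with $r=3$ and $\ell=\lceil2p^{2/3}\rceil$.
    Since
    \[
        \frac C{\log p}+\frac{C\log p}{p^{1/3}}\le\frac1{100},
    \]
    the points lie on $O(H^{1/100})$ $\QQ$-sets of dimension at most $2$.

    Lemma~\ref{lem:components} replaces each of these sets by boundedly many fields, admissible curves and admissible surfaces.
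    By Lemmas~\ref{lem:surfaces} and~\ref{lem:determinant}, the points on each surface lie on $O(H^{3/100})$ $\QQ$-sets of dimension at most $1$.
    Apply Lemma~\ref{lem:components} to these as well.
    We are left with $O(H^{1/25})$ fields and $O(H^{1/25})$ admissible curves.

    The fields contribute $O(H(\log H)^{p-1})$ by Lemma~\ref{lem:few-fields}.
    By Lemma~\ref{lem:determinant}, each curve with $m(Z)\ge2$ has $O(H^{51/100})$ points, so these curves contribute $O(H^{55/100})$.
    By Lemmas~\ref{lem:curves} and~\ref{lem:lines}, the curves with $m(Z)=1$ contribute $O(H^{1/25}+H)$.
    This proves the upper bound.

    For the lower bound, fix a cyclic field $K$ of degree $p$.
    It is totally real.
    Consider the disjoint boxes $T_\sigma/2<\sigma(\gamma)\le T_\sigma$, where the $T_\sigma$ are powers of $2$, large in terms of $K$, with $2^{-p-1}H<\prod_\sigma T_\sigma\le2^{-p}H$.
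    There are $\gg(\log H)^{p-1}$ such boxes, and each contains $\gg H$ elements of $\OO_K$.
    Only $O(H^{1/p})$ of these elements are rational.
    The others give $\gg H(\log H)^{p-1}$ polynomials in $B(H;C_p)$.

    None of these is a de Moivre polynomial.
    Indeed, if \eqref{eq:demoivre} is irreducible and $\zeta$ is a primitive $p$-th root of unity, then its splitting field contains the nonzero numbers $\theta_i=\zeta^iw+\zeta^{-i}b/w$.
    It therefore contains $(\theta_1+\theta_{-1})/\theta_0=\zeta+\zeta^{-1}$, whose degree $(p-1)/2$ does not divide $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asymptotic}]
    By Proposition~\ref{prop:demoivre} and Theorem~\ref{thm:structure},
    \[
        (1-o(1))|\cM_p(H)|\le\bigl|B(H;\AGL_1(\FF_p))\bigr|\le|\cS_p(H)|\le|\cM_p(H)|+O\bigl(H(\log H)^{p-1}\bigr).
    \]
    Both ends are asymptotic to $c_pH^{1+3/(p-1)}$.
\end{proof}

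\end{document}
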